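\documentclass{article}
\usepackage{amssymb,amsmath}
\def\R{{\mathbb R}} \def\Z{{\mathbb Z}} \def\H{{\mathbb H}}
\def\SL{{\rm SL}} \def\PSL{{\rm PSL}}
\def\Tr{\mathop{\rm Tr}\nolimits} \def\tr{\mathop{\rm tr}\nolimits}
\def\gap{\mathop{\rm gap}\nolimits}
\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\def\phi{\varphi} \def\eps{\varepsilon} \def\le{\leqslant} \def\ge{\geqslant}
\def\cB{{\cal B}} \def\cF{{\cal F}} \def\cG{{\cal G}} \def\cK{{\cal K}}
\def\cN{{\cal N}} \def\cR{{\cal R}} \def\cT{{\cal T}}
\newcommand{\sect}[1]{\bigskip\noindent{\bf\large #1}\nopagebreak\medskip}
\newcommand{\punkt}[1]{\smallskip{\bf #1}}

\begin{document}

\begin{center}\Large\bf
The Weyl bound for triple products with two varying factors\\
and\\ decoupling for Clebsch--Gordan matrices
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\sc Abstract.} {\small Let $\phi_1$ be a fixed Maass form on a compact
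hyperbolic surface, arithmetic or not. We prove the Weyl bound for
$\int\phi_1\phi_2\phi_3$ uniformly in both Maass forms $\phi_2$, $\phi_3$.
The Clebsch--Gordan coefficients of the principal series
are arranged into a twisted Toeplitz matrix. Its norm is
estimated by a decoupling inequality in the Schatten class of order 6.

In the Addendum we treat the modular group and obtain
$L(1/2,\phi_1\times\phi_2\times\phi_3)\ll(t_2+t_3)^{4/3+\eps}$ and a similar
bound for Rankin--Selberg $L$-functions.}

\sect{\S1. Automorphic motivation and statement of results}

\punkt{1.1. Triple products.}
Neretin \cite{Ner} studied the Casimir operator of a tensor product of two
representations of $\SL_2(\R)$ on the eigenspaces of the rotation group. It is
a hypergeometric operator on the line $\Re z=1/2$ with spectrum of
multiplicity~2. The same operator appears in a question of another kind, the
size of triple products of Maass forms.

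Let $\Gamma$ be a lattice in $G=\PSL_2(\R)$ and $Y=\Gamma\backslash\H$. Let
$\phi_1,\phi_2,\phi_3$ be $L^2$-normalized Laplace eigenfunctions on $Y$ with
eigenvalues $\frac14+t_j^2$. We assume throughout that $t_j\ge0$, which
excludes finitely many eigenvalues, and that $t_2\le t_3$. The form $\phi_1$
is fixed. Put
$$\gamma=t_2+t_3,\qquad \beta=t_3-t_2,\qquad T=1+\gamma,\qquad R=1+\beta,$$
$$d=TR\,e^{\pi\beta}\Bigl|\int_Y\phi_1\phi_2\phi_3\Bigr|^2.\eqno(1.1)$$
For Hecke--Maass forms, Watson's formula \cite{Wat} identifies $d$, up to a
factor $T^{o(1)}$, with the central value of an $L$-function of degree 8 and
conductor $\asymp T^4R^4$. So $d\ll TR$ is called the convexity bound. For
$R\asymp T$, the estimate $d\ll T^{4/3+\eps}$ is called the Weyl bound.

The case where $\phi_2$ is also fixed has a long history. Sarnak \cite{Sar}
found the rate of exponential decay. Bernstein and Reznikov
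\cite{BR1,BR2} proved $d\ll T^2$, and later $d\ll T^{5/3}$ \cite{BR3}. Blomer,
Jana and Nelson \cite{BJN} reached the Weyl bound for $\SL_2(\Z)$. Adve et al.\
\cite{A+} reached it for every lattice when the two fixed forms are
holomorphic.

\punkt{1.2. The problem of two varying factors.}
In all these results the constants depend on $\phi_2$. But the triple product is
a matrix element of multiplication by $\phi_1$, and it is natural to let both
indices grow. {\it Does the Weyl bound hold uniformly in $\phi_2$ and
$\phi_3$?}

For congruence groups, subconvex bounds with several varying factors come from
amplification and spectral reciprocity, see \cite{MV,HMN,HY}. For
$t_2\asymp t_3\asymp t_3-t_2$ and three cusp forms we know of no earlier bound
of Weyl strength. On non-arithmetic surfaces we know of no bound below
convexity in this range.

\punkt{1.3. Notation.}
Let $X=\Gamma\backslash G$, with invariant probability measure. Implied
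constants may depend on $\Gamma$, $\phi_1$, on the small numbers $\eps$,
$\delta$, and on the orders of derivatives and of decay that occur. They
{\it never} depend on $\phi_2$, $\phi_3$. The value of $\eps$ may change from
line to line.

\punkt{1.4. The uniform Weyl bound.}

{\sc Theorem 1.1.} {\it Let $Y$ be compact. For all $\phi_2$, $\phi_3$,}
$$d\ll T^{1+\eps}\min(T,R^2)^{1/3}.\eqno(1.2)$$
{\it In particular, $d\ll T^{4/3+\eps}$.}

\smallskip
{\sc Remark.} This is the Weyl bound whenever the conductor does not drop. It
saves at least $R^{1/3-\eps}$ over convexity as soon as $R$ exceeds a positive
power of $T$. It saves nothing for bounded $R$, the range of quantum unique
ergodicity.

\punkt{1.5. $L$-functions.}
We write $L$-functions without $\Gamma$-factors.

{\sc Theorem 1.2.} {\it Let $\phi_1$ be a fixed Hecke--Maass cusp form for
$\SL_2(\Z)$.}

a) {\it Let $\phi_2$, $\phi_3$ be Hecke--Maass cusp forms such that
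$\phi_1\phi_2\phi_3$ is even. Then}
$$L(\tfrac12,\phi_1\times\phi_2\times\phi_3)\ll
T^{1+\eps}\min(T,R^2)^{1/3}\le T^{4/3+\eps}.$$

b) {\it Let $f$ be a Hecke--Maass cusp form of the same parity as $\phi_1$, with
parameter $t_f$. Let $t\ge1$, $T=1+t+t_f$, $R=1+|t-t_f|$. Then}
$$L(\tfrac12+it,\phi_1\times f)\ll
T^{1/2+\eps}\min(T,R^2)^{1/6}\le T^{2/3+\eps}.$$

{\sc Remark.} In b), the exponent $2/3$ is due to Jutila and Motohashi \cite{JM}
for $t\ll t_f^{2/3}$, and to \cite{BJN} for fixed $f$. Weyl bounds for
Rankin--Selberg $L$-functions are also the subject of the recent preprint
\cite{Wan}. We have not compared the ranges, and claim no priority for any part
of b) that it may contain.

\punkt{1.6. The method.}
As in \cite{BR2,BR3}, we evaluate the automorphic trilinear functional on a test
function. As in \cite{A+}, this function is not a product. From \cite{Ner} we
take the reduction of the Casimir operator. Its multiplicity 2 reduces the
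functional to two numbers. A stationary phase computation determines the phase $\Phi$ of the
Clebsch--Gordan coefficients and shows that
$$\partial_n\partial_m(\partial_n+\partial_m)\Phi\ne0 .$$
This is the usual nondegeneracy condition for trilinear oscillatory integrals of
convolution type, cf.\ \cite{CLTT}.

The triple product then becomes a bilinear form in the weight vectors attached
to $\phi_2$, $\phi_3$. Its matrix is essentially $e^{i\Phi(n,m)}u_{n-m}(x)$,
where the $u_\ell$ are the weight vectors attached to $\phi_1$. The main new
step is to bound the norm of this matrix by a noncommutative version of
decoupling for the parabola. After that, only $L^2$ information on $\phi_2$,
$\phi_3$ is needed, and this gives the uniformity.

The iteration in Lemma 3.1 is that of Li \cite{Li} and
Guo--Li--Yung--Zorin-Kranich \cite{GLYZ}, which goes back to Wooley's efficient
congruencing. We show that it works for matrices. For other decoupling
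inequalities in Schatten classes, see \cite{Sam}. Proposition 4.1 combines the
cone theorem of Bourgain and Demeter \cite{BD} with the invariance of automorphic
norms used in \cite{BR1}. It may be compared with the $L^4$ bound for weight
vectors in \cite{BR3}.

\punkt{1.7. Plan.}
The Clebsch--Gordan coefficients are studied in \S2, the matrices in \S3, and
the functions $u_\ell$ in \S4. Theorem 1.1 is proved in \S5 and Theorem 1.2 in
the Addendum.

\sect{\S2. The hypergeometric operator on the line $\Re z=1/2$ and the
Clebsch--Gordan coefficients}

\punkt{2.1. Principal series.}
The group $G$ acts on $S^1=\R/2\pi\Z$ by M\"obius maps. Let $V_t=C^\infty(S^1)$,
with the norm of $L^2(d\theta/2\pi)$ and the unitary action
$$\pi_t(g)v(\theta)=|(g^{-1})'(\theta)|^{1/2+it}\,v(g^{-1}\theta).$$
Put $e_n=e^{in\theta}$. The complexified Lie algebra has a basis $W,E_+,E_-$
with $\overline{E_+}=-E_-$ and
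$$We_n=ne_n,\qquad E_\pm e_n=\bigl(n\pm(\tfrac12+it)\bigr)e_{n\pm1}.
\eqno(2.1)$$
The Casimir operator $\Omega=\frac12(E_+E_-+E_-E_+)-W^2$ equals $\frac14+t^2$ on
$V_t$.

Each $\phi_j$ determines an isometric intertwining map
$\Theta_j:V_{t_j}\to C^\infty(X)$ with $\Theta_je_0=\phi_j$. If $Y$ is compact,
or if $\phi_1$ is a cusp form, there is an integer $k$ such that
$$\sup_X|\Theta_1v|\ll\|v\|_{H^k(S^1)}.\eqno(2.2)$$

\punkt{2.2. The Casimir operator of $V_{t_2}\otimes V_{t_3}$.}
On the tensor product,
$$\Omega=\tfrac12+t_2^2+t_3^2+E_+\otimes E_-+E_-\otimes E_+-2W\otimes W.$$
Put $\rho=\theta_2-\theta_3\in(0,2\pi)$ and $x=\frac12\cot(\rho/2)$. Write a
vector of weight $\ell$ as
$e^{i\ell(\theta_2+\theta_3)/2}(\sin\frac\rho2)^{-1-i\gamma}h(x)$. Then $\Omega$
acts on $h$ as $\frac14-D$, where
$$D=\frac d{dx}\Bigl(\frac14+x^2\Bigr)\frac d{dx}
+\frac{(\ell-i\beta)^2}{4(1/2+ix)}+\frac{(\ell+i\beta)^2}{4(1/2-ix)}+\frac14 .$$
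This is the operator (2.1) of \cite{Ner}. The vectors $e_n\otimes e_{-m}$ with
$n-m=\ell$ become, up to constant factors, the basis (3.1) of that paper. We
shall use the eigenvalue equation for $D$ written in this basis.

Let $\Lambda$ be a continuous invariant trilinear functional on
$V_{t_1}\times V_{t_2}\times V_{t_3}$. Fix $\ell$, and put $m=n-\ell$ and
$C_n=\Lambda(e_{-\ell},e_n,e_{-m})$. By invariance, $\Omega$ can be moved from
the last two factors to the first. So (2.1) gives
\begin{multline}
(n+\tfrac12+it_2)(m+\tfrac12+it_3)C_{n+1}
+(n-\tfrac12-it_2)(m-\tfrac12-it_3)C_{n-1}\\
=(2mn+t_2^2+t_3^2+\tfrac14-t_1^2)\,C_n.\tag{2.3}
\end{multline}

\punkt{2.3. Multiplicity two.}
For $\{i,j,l\}=\{1,2,3\}$ put
$$\cK(\theta)=\prod_{i<j}
\Bigl|\sin\frac{\theta_i-\theta_j}2\Bigr|^{-1/2+\sqrt{-1}\,(t_i+t_j-t_l)}.$$
This function is integrable on $(S^1)^3$. The triples of distinct points form
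two $G$-orbits $O_\pm$, and we take $(0,3\pi/2,\pi)\in O_+$. The functionals
$$\Lambda_\pm(\cT)=(2\pi)^{-3}\int_{O_\pm}\cT\,\cK\,d\theta$$
are invariant and linearly independent.

\smallskip
{\sc Lemma 2.1.} {\it Every $\Lambda$ is of the form
$a_+\Lambda_++a_-\Lambda_-$.}

{\sc Proof.} Take $\ell=0$. The outer coefficients in (2.3) never vanish, so
$C_0$, $C_1$ determine all $C_n$. If $C_0=C_1=0$, then
$\Lambda(e_0,\cdot,\cdot)=0$. The vectors $v$ with $\Lambda(v,\cdot,\cdot)=0$
form an invariant subspace, so $\Lambda=0$ by (2.1). Hence the space of
functionals has dimension at most 2.\hfill$\square$

\smallskip
From now on $a_\pm$ are the coefficients of
$$\Lambda(v_1,v_2,v_3)=\int_X\Theta_1v_1\cdot\Theta_2v_2\cdot\Theta_3v_3 .$$
The integral of $\cK$ is evaluated in \cite{BR2}:
$$\Lambda_\pm(e_0,e_0,e_0)=
\frac{\Gamma\bigl(\frac14+\frac i2(t_1+t_2+t_3)\bigr)}{2\pi^{3/2}}
\prod_{l=1}^3
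\frac{\Gamma\bigl(\frac14+\frac i2(t_1+t_2+t_3-2t_l)\bigr)}
{\Gamma(\frac12+it_l)}.\eqno(2.4)$$
By Stirling's formula, its squared modulus is $\asymp e^{-\pi\beta}/(TR)$.
Therefore
$$d\asymp|a_++a_-|^2.\eqno(2.5)$$

\punkt{2.4. The test function.}
Put $\psi=\theta_3-\theta_1$ and $\sigma(\theta)=\log|\sin(\theta/2)|$. Let
$\chi(\rho,\psi)\ge0$ be a fixed nonzero smooth function supported near
$(\pi/2,\pi)$, and let $\cT=\chi/\cK$. Then $\Lambda_-(\cT)=0$, and
$\Lambda_+(\cT)$ is a positive constant. We have
$$\cT=\sum_{n,\ell}\tau(n,\ell)\,e_{-\ell}\otimes e_n\otimes e_{\ell-n},\qquad
\tau(n,\ell)=\iint\chi_1(\rho,\psi)\,e^{-iS}\,d\rho\,d\psi,\eqno(2.6)$$
where $\chi_1$ is smooth, has the same support as $\chi$, does not depend on
$t_2,t_3$, and
$$S=\gamma\sigma(\rho)+\beta\bigl(\sigma(\psi)-\sigma(\psi+\rho)\bigr)
+n\rho+\ell\psi .$$
Consider the boxes
$$\cB(c)=\{(n,\ell)\in\R^2:\ |n+t_3|\le c\gamma,\ |\ell+\beta/2|\le c\beta\}.$$

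{\sc Lemma 2.2.} {\it There are $c_0>0$ and, for all $\gamma\ge\beta>0$, a real
function $\Phi$ on $\cB(c_0)$ such that, for $i,j\ge0$,
$$|\partial_n^i\partial_\ell^{j+1}\Phi|\ll\gamma^{-i}\beta^{-j},\qquad
|\partial_n\partial_\ell(\partial_n+\partial_\ell)\Phi|\gg(\gamma\beta)^{-1},
\eqno(2.7)$$
and the following holds. Given $c_1\in(0,c_0)$, let the support of $\chi$ be
small enough. If $\gamma$ is large and $\beta\ge\gamma^\delta$, then for every
$p$
$$\tau(n,\ell)=(\gamma\beta)^{-1/2}\omega(n,\ell)e^{i\Phi(n,\ell)}
+O\bigl(\gamma^{-p}(1+|n|+|\ell|)^{-p}\bigr),\eqno(2.8)$$
where $\omega$ is supported in $\cB(c_1)$ and
$|\partial_n^i\partial_\ell^j\omega|\ll\gamma^{-i}\beta^{-j}$.}

\smallskip
{\sc Proof.} Put $\mu=\beta/\gamma\in[0,1]$, $\nu=n/\gamma$,
$\lambda=\ell/\beta$. If $|\nu|$ or $|\lambda|$ is large, integration by parts
puts $\tau$ into the error term. In the remaining range we apply stationary
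phase with parameters (\cite{Hor}, \S7.7) twice.

In the variable $\psi$, the large parameter is $\beta$ and the phase is
$\sigma(\psi)-\sigma(\psi+\rho)+\lambda\psi$. The point $(\pi/2,\pi)$ is critical
for $\lambda=-1/2$, and the second derivative there is $1/4$. The critical value
$g(\rho,\lambda)$ has $g_{\rho\rho}=-1/2$ there.

In the variable $\rho$, the large parameter is then $\gamma$ and the phase is
$\sigma(\rho)+\nu\rho+\mu g(\rho,\lambda)$. The point $\pi/2$ is critical for
$\nu=-(1+\mu)/2$, that is, for $n=-t_3$. The second derivative there is
$-(1+\mu)/2$.

Both critical points are nondegenerate uniformly in $\mu\in[0,1]$. Keeping
sufficiently many terms of the two expansions, we get (2.8), where $-\Phi$ is the
critical value of $S$. The critical point $(\rho,\psi)$ is a smooth function of
$(\nu,\lambda,\mu)$, and
$$\partial_n\Phi=-\rho,\qquad\partial_\ell\Phi=-\psi .$$
This gives the first estimate in (2.7). The second is proved in the next
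subsection.

\punkt{2.5. Curvature of the phase.}
In this subsection the independent variables are $n$ and $m=n-\ell$. We must
show that $|\partial_n\partial_m\rho|\gg(\gamma\beta)^{-1}$. Since
$x=\sigma'(\rho)$, the equations of the critical point are
$$n+\gamma x=\beta\sigma'(\psi+\rho),\qquad m+\gamma x=\beta\sigma'(\psi).$$
The addition formula for the cotangent eliminates $\psi$:
$$\beta x(m-n)=(m+\gamma x)(n+\gamma x)+\beta^2/4 .$$
Multiplying by $2\sin^2(\rho/2)$, we obtain
$$\Re\bigl[(n+it_2)(m+it_3)e^{i\rho}\bigr]=mn+\tfrac12(t_2^2+t_3^2).\eqno(2.9)$$
This is the characteristic equation of (2.3). Denote its right-hand side by $q$
and put
$$\cG=(n^2+t_2^2)(m^2+t_3^2)-q^2
=\gamma^2\beta^2\bigl(\lambda\nu+\tfrac14(1-\mu)^2\lambda^2-\tfrac14\bigr).$$
At the centre of the box, the last bracket equals $(1+\mu)^2/16$. So
$\cG\asymp\gamma^2\beta^2$ on $\cB(c_0)$ if $c_0$ is small. By (2.9),
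$$\rho=\pm\vartheta-\arg(n+it_2)-\arg(m+it_3),\qquad
\vartheta=\arccos\frac q{\sqrt{(n^2+t_2^2)(m^2+t_3^2)}},$$
with a constant sign. Now $\cG_n=2t_3^2n-(t_2^2+t_3^2)m$, and
$$\partial_m\vartheta=-\frac{\cG_n}{2(m^2+t_3^2)\sqrt{\cG}},\qquad
t_3^2\cG-\tfrac14\cG_n^2=-\tfrac14\gamma^2\beta^2(m^2+t_3^2).$$
Hence
$$\pm\partial_n\partial_m\rho=\partial_n\partial_m\vartheta
=\frac{\gamma^2\beta^2}{4\,\cG^{3/2}}\asymp\frac1{\gamma\beta}.$$
This completes the proof of Lemma 2.2.\hfill$\square$

\sect{\S3. Decoupling for matrices}

\punkt{3.1. Two trace inequalities.}
Consider bounded measurable functions on $X$ whose values are square matrices of
a fixed order. Put
$$\Tr A=\int_X\tr A(x)\,dx,\qquad \|A\|_p=\bigl(\Tr(AA^*)^{p/2}\bigr)^{1/p}.$$
These norms satisfy H\"older's inequality. Let $P=AA^*$ and $Q=BB^*$. Then
$$\Tr PQ^2\le(\Tr QP^2)^{1/2}\,\|B\|_6^3,\eqno(3.1)$$
$$\|A^*B\|_3^3\le(\Tr PQ^2)^{1/2}(\Tr QP^2)^{1/2}.\eqno(3.2)$$
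The first is the Cauchy--Schwarz inequality for $\Tr(Q^{1/2}P\cdot Q^{3/2})$. For
the second, note that $A^*B$ and $P^{1/2}Q^{1/2}$ have the same singular values.
The Lieb--Thirring inequality (see \cite{Ara}) states that
$\tr(Q^{1/2}PQ^{1/2})^r\le\tr P^rQ^r$ for $r\ge1$. Take $r=3/2$ and apply
Cauchy--Schwarz to $\Tr(Q^{1/2}P\cdot P^{1/2}Q)$.

\punkt{3.2. An abstract decoupling lemma.}
Let $A_1,\dots,A_N$ be such matrix functions. For an interval
$J\subset\{1,\dots,N\}$ put $A_J=\sum_{j\in J}A_j$ and $P_J=A_JA_J^*$. Let
$\gap(J,J')$ be the number of integers strictly between the two intervals; it is
0 if they meet.

\smallskip
{\sc Lemma 3.1.} {\it Suppose that $\|A_j\|_6\le1$ for all $j$, and that for some
$C_0\ge1$
$$|\Tr A_{J_1}A_{J_2}^*P_{J'}^2|\le N^{-2}\quad\text{whenever}\quad
\gap(J_1,J_2)\gap(J_2,J')\ge C_0|J'|^2.\eqno(3.3)$$
Then $\|A_1+\dots+A_N\|_6\ll N^{1/2+\eps}$, with a constant depending only on
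$C_0$ and $\eps$.}

\smallskip
{\sc Proof.} Consider the statement
$$\|A_J\|_6\ll|J|^{1/2+\eta}\quad\text{for all intervals $J$ and all such
families.}\eqno(3.4)$$
It is true for $\eta=1/2$. Fix an integer $r\ge2/\eps$. We show that (3.4) for
some $\eta\ge\eps$ implies (3.4) for $\eta\cdot2^r/(2^r+1)$. Finitely many such
steps prove the lemma.

Let $K\ge2$ be an integer. Put $s=K^{2^r}$ and $L_i=s/K^{2^i}$ for $0\le i\le r$.
Thus $L_{i+1}=L_i^2/s$ and $L_r=1$. Also put $L_{-1}=L_0$. Define
$$b(J,J')=\Tr P_JP_{J'}^2=\|P_{J'}A_J\|_2^2,\qquad
U_i=1+\max\frac{b(J,J')}{L_{i-1}L_i^2},$$
where the maximum is over $|J|\le L_{i-1}$, $|J'|\le L_i$, $\gap(J,J')\ge s$.

Take such a pair with $i<r$. Cut $J$ into at most $L_{i-1}/L_{i+1}$ consecutive
pieces, all but the last of length $L_{i+1}$. Then
$$b(J,J')=\sum_{J_1,J_2}\Tr A_{J_1}A_{J_2}^*P_{J'}^2 ,$$
where $J_1,J_2$ run over the pieces. By (3.3), the terms with
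$\gap(J_1,J_2)\ge C_0L_{i+1}$ contribute at most 1 in total. Each other term is
at most $b(J_1,J')^{1/2}b(J_2,J')^{1/2}$. So
$b(J,J')\ll1+\sum_{J_1}b(J_1,J')$. By (3.1) and (3.4),
$$b(J_1,J')\le b(J',J_1)^{1/2}\|A_{J'}\|_6^3
\ll(U_{i+1}L_iL_{i+1}^2)^{1/2}L_i^{3/2+3\eta}.$$
It follows that $U_i\ll U_{i+1}^{1/2}L_i^{3\eta}$. H\"older's inequality and
(3.4) give $U_r\ll s^{2\eta}$. Since $L_i^{2^{-i}}=s^{2^{-i}}/K$, we obtain
$$U_0\ll s^{2\eta2^{-r}}\prod_{i=0}^{r-1}L_i^{3\eta2^{-i}}
\le s^{6\eta}K^{-3\eta r}.$$
By (3.2), if $|J|,|J'|\le L_0$ and $\gap(J,J')\ge s$, then
$$\|A_J^*A_{J'}\|_3\ll L_0\,s^{2\eta}K^{-\eta r}.\eqno(3.5)$$

Now let $|I|\le Ks$. Cut $I$ into at most $K$ consecutive intervals $I_a$, all
but the last of length $s$. We have
$$\|A_I\|_6^2=\|A_I^*A_I\|_3\le\sum_{a,a'}\|A_{I_a}^*A_{I_{a'}}\|_3 .$$
For $|a-a'|\le1$ use H\"older's inequality and (3.4). For the other pairs, cut
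both intervals into at most $K$ pieces of length $\le L_0$ and use (3.5). As
$\eta r\ge2$, this gives
$$\|A_I\|_6^2\ll Ks^{1+2\eta}+K^4L_0s^{2\eta}K^{-\eta r}\ll Ks\cdot s^{2\eta}.$$
For a given $I$, choose the least $K\ge2$ with $Ks=K^{2^r+1}\ge|I|$. We get (3.4)
with the smaller exponent.\hfill$\square$

\punkt{3.3. Twisted Toeplitz matrices.}
Let $\gamma$ be large and $\gamma^\delta\le\beta\le\gamma$. Let $\Phi$ and
$\omega$ be as in Lemma 2.2. We take $c_1\le c_0/20$, sufficiently small in terms
of the constants in (2.7).

\smallskip
{\sc Proposition 3.2.} {\it Let $u_\ell$, $|\ell|\le\gamma$, be bounded functions
on $X$ such that for all complex numbers $z_\ell$
$$\Bigl\|\sum z_\ell u_\ell\Bigr\|_{L^6(X)}\le
\Bigl(\sum|z_\ell|^2\Bigr)^{1/2}.\eqno(3.6)$$
Let $A(x)$ be the matrix with entries
$$A(n,m)=\omega(n,n-m)\,e^{i\Phi(n,n-m)}\,u_{n-m}(x).$$
Then the function $x\mapsto\|A(x)\|_{\rm op}$ has $L^6(X)$-norm}
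$$\ll\gamma^\eps\beta^{1/2}\min(\gamma,\beta^2)^{1/6}.$$

We use the following remark twice. Suppose that a function of two variables is
smooth on the double of a rectangle with sides $l_1,l_2$, and that its derivatives
of order $(i,j)$ are $O(l_1^{-i}l_2^{-j})$. Cut it off and expand in a Fourier
series. On the rectangle it becomes
$$\sum_j\kappa_j\,f_j\otimes g_j,\qquad|f_j|=|g_j|=1,\qquad
\sum|\kappa_j|\ll1.\eqno(3.7)$$

\punkt{3.4. Proof for $\beta\ge\gamma^{1/2}$.}
Put $B=\lceil c_1(\gamma\beta)^{1/3}\rceil$, so that $B\le c_1\beta+1$. Cut the
range of $\ell$ into $N\ll\beta/B$ consecutive intervals $\Delta_j$ of length
$B$. Let $A_j$ be the part of $A$ with $n-m\in\Delta_j$.

Denote by $h(n,\ell)$ the mixed derivative
$\partial_n\partial_m[\Phi(n,n-m)]$, expressed in the variables $n,\ell$. Thus
$h=-\partial_\ell(\partial_n+\partial_\ell)\Phi$, and (2.7) gives
$$|\partial_n^i\partial_\ell^jh|\ll\gamma^{-i}\beta^{-1-j},\qquad
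|\partial_nh|\asymp(\gamma\beta)^{-1}\asymp B^{-3}.\eqno(3.8)$$
The constants in $|\partial_nh|\asymp(\gamma\beta)^{-1}$ do not depend on $c_1$.

\smallskip
{\sc Step 1: $\|A_j\|_6^6\ll\gamma B^3$.} Cut the rows into $O(\gamma/B)$
intervals $I$ of length $B$. The corresponding blocks of $A_j$ occupy the
rectangles $I\times(I-\Delta_j)$. Blocks taken through one have disjoint rows and
disjoint columns. So it suffices to bound the sixth power of the norm of one
block by $O(B^4)$.

Fix $n_*\in I$ and choose $H$ with $H''(\ell)=-h(n_*,\ell)$. The mixed derivative
of $\Phi(n,n-m)-H(n-m)$ is $h(n,\ell)-h(n_*,\ell)$. By (3.8), its derivatives of
order $i\ge0$ are $O(B^{-2-i})$ on the doubled rectangle. Integrating twice, we get
$$\Phi(n,n-m)=H(n-m)+f(n)+g(m)+\cR(n,m),\qquad
|\partial^\alpha\cR|\ll B^{-|\alpha|}.$$
Apply (3.7) to $\omega e^{i\cR}$. Unimodular factors of rows and columns do not
change the norm. So we may replace the block by the Toeplitz matrix whose entries
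are $e^{iH(\ell)}u_\ell$ for $\ell\in\Delta_j$ and 0 otherwise. This is a
submatrix of a circulant of order $3B$ with eigenvalues
$$\sum_{\ell\in\Delta_j}e^{iH(\ell)+2\pi i\ell a/3B}\,u_\ell(x),\qquad
a=1,\dots,3B.$$
By (3.6), the sum of their sixth absolute moments is at most $3B^4$.

\smallskip
{\sc Step 2: condition (3.3).} The trace $\Tr A_{J_1}A_{J_2}^*P_{J'}^2$ is the
integral over $X$ of
$$\sum A(n_1,m_1)\overline{A(n_2,m_1)}A(n_2,m_2)\overline{A(n_3,m_2)}
A(n_3,m_3)\overline{A(n_1,m_3)} .$$
Here $n_1-m_1$ lies in some $\Delta_j$ with $j\in J_1$, and $n_2-m_1$ in one with
$j\in J_2$. The other four differences lie in intervals with $j\in J'$. Put
$\Sigma=|n_1-n_2|\,|m_1-m_2|$. Under the assumption in (3.3),
$$\Sigma\ge B^2\gap(J_1,J_2)\gap(J_2,J')\ge C_0(B|J'|)^2
\ge C_0|n_1-n_3|\,|m_2-m_3| .$$

Group together the terms that differ by a common shift $y\in\Z$ of all six
indices. The product of the six functions $u_\ell$, $\bar u_\ell$ is the same
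throughout a group, and its integral has modulus at most 1. The total phase is
$$\Psi(y)=\int_{n_2}^{n_1}\!\!\int_{m_2}^{m_1}h(n+y,n-m)\,dm\,dn
+\int_{n_3}^{n_1}\!\!\int_{m_3}^{m_2}h(n+y,n-m)\,dm\,dn .$$
On the support of the amplitude, both rectangles lie in $\cB(3c_1)$. There
$\partial_nh$ has constant sign. If $C_0$ is large, the first integral dominates
in $\Psi'$, and (3.8) gives
$$|\Psi'|\asymp\frac\Sigma{\gamma\beta},\qquad
|\Psi^{(i)}|\ll\frac\Sigma{\beta\gamma^i}\quad(i\ge1).$$
Since $\Sigma\le(2c_1\beta)^2$, we have $|\Psi'|\le1$ for small $c_1$. On the other
hand, $\Sigma/\beta\ge B^2/\beta\gg\gamma^{1/3}$. The amplitude is smooth at scale
$\gamma$. By Poisson summation and integration by parts, the sum over $y$ is
$O(\gamma^{-100})$. There are $O(\gamma^5)$ groups, so the trace is
$O(\gamma^{-95})$.

\smallskip
Thus Lemma 3.1 applies to the matrices $A_j/(C\gamma^{1/6}B^{1/2})$, with a
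suitable constant $C$. It gives
$$\|A\|_6\ll\gamma^{1/6}B^{1/2}N^{1/2+\eps}\ll\gamma^{1/6+\eps}\beta^{1/2}.$$
It remains to note that $\|A(x)\|_{\rm op}^6\le\tr(A(x)A(x)^*)^3$.

\punkt{3.5. Proof for $\beta<\gamma^{1/2}$.}
Here no decoupling is needed. Cut the rows into $O(\beta)$ intervals $I$ of length
$\lceil\gamma/\beta\rceil\ge\beta$. Again blocks taken through one have disjoint
rows and columns, so $\|A\|_{\rm op}\le2\max_I\|A^I\|_{\rm op}$, where $A^I$ is the
block with rows in $I$.

On a block, (2.7) gives $\Phi(n,\ell)=f(n)+H(\ell)+\cR(n,\ell)$ with
$|\partial_n^i\partial_\ell^j\cR|\ll(\gamma/\beta)^{-i}\beta^{-j}$. Apply (3.7) to
$\omega e^{i\cR}$, now in the variables $n,\ell$. This reduces $A^I$ to Toeplitz
matrices with entries $z_\ell u_\ell(x)$, where $|z_\ell|\le1$ and
$|\ell|\le\beta$. The norm of such a matrix is at most the maximum of its symbol.
Since the symbol has degree at most $\beta$,
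$$\max_\theta\Bigl|\sum z_\ell u_\ell(x)e^{i\ell\theta}\Bigr|^6\ll
\beta\int_0^{2\pi}\Bigl|\sum z_\ell u_\ell(x)e^{i\ell\theta}\Bigr|^6d\theta .$$
By (3.6), $\int_X\|A^I\|_{\rm op}^6\ll\beta^4$. Summing over $I$, we get
$\int_X\|A\|_{\rm op}^6\ll\beta^5$. Proposition 3.2 is proved.\hfill$\square$

\sect{\S4. Sixth moments in the fixed representation}

\punkt{4.1. Statement.}
Put $\cN(v)=\|\Theta_1v\|_{L^6(X)}$. This norm is $G$-invariant.

\smallskip
{\sc Proposition 4.1.} {\it If {\rm(2.2)} holds, then
$\cN(v)\ll\|v\|_{H^\eps(S^1)}$.}

\smallskip
We use the decoupling theorem for the cone (\cite{BD}, Theorem 1.2) in the
following form. Let $0<h<1$, and let $\xi_j\in[-3,3]$ be $h$-separated points.
Let $f_j$ be Schwartz functions on $\R^3$ such that $\hat f_j$ is supported within
$O(h^2)$ of the sector
$$\{p(1,\xi,\xi^2):\ 1\le|p|\le2,\ |\xi-\xi_j|\le h\}.$$
Then
$$\Bigl\|\sum f_j\Bigr\|_6\ll h^{-\eps}
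\Bigl(\sum\|f_j\|_6^2\Bigr)^{1/2}.\eqno(4.1)$$
The inequality is unchanged under dilations of $\R^3$.

\punkt{4.2. Proof.}
Use a partition of unity and pass to the coordinate $\xi=\tan(\theta/2)$. Then
$G$ acts on functions of $\xi$ by the same formula as in 2.1. It suffices to prove
$$\cN(u)\ll\|u\|_{H^s(\R)}\quad\text{for smooth $u$ supported in $[-1,1]$}
\eqno(4.2)$$
for every $s>0$. By (2.2), this holds for $s=k$. Assume it for some
$s\in(0,k]$. By affine invariance it then holds for supports in any fixed
interval. We shall deduce (4.2) for every exponent greater than
$\max(5s/6,\,s-1/3)$. Iteration then completes the proof.

Fix $\zeta\in C_c^\infty(-2,2)$ equal to 1 on $[-1,1]$. By dyadic decomposition, it
is enough to show that
$$\cN(\zeta v)\ll M^{5s/6+\eps}+M^{s-1/3}\eqno(4.3)$$
when $M$ is large, $\|v\|_2=1$, and $\hat v$ is supported in $M\le|p|\le2M$.

For $Z\in\R^3$ put $q_Z(\xi)=Z_0+Z_1\xi+Z_2\xi^2$ and
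$v_Z(\xi)=v(\xi+q_Z(\xi))$. Let $g_Z\in G$ be the time-one map of the vector field
$q_Z\partial_\xi$. On $[-3,3]$ we have $g_Z\xi=\xi+q_Z(\xi)+O(|Z|^2)$, together
with all derivatives. Put $r=M^{-2/3}$. For $|Z|\le r$ and $0\le j\le k$, the mean
value theorem gives
$$\|\pi_{t_1}(g_Z^{-1})(\zeta v)-\zeta v_Z\|_{H^j}\ll(r+Mr^2)M^j\ll M^{j-1/3}.$$
By interpolation, (4.2) and the invariance of $\cN$,
$$\cN(\zeta v)\le\cN(\zeta v_Z)+O(M^{s-1/3})\qquad(|Z|\le r).\eqno(4.4)$$

Put $h=M^{-1/6}$. Write $\zeta=\sum\zeta_j$, where $\zeta_j$ is smooth at scale
$h$ and supported in $|\xi-\xi_j|\le h$. Let $w$ be a Schwartz function on $\R^3$
such that $|w|\ge1$ on the unit ball and $\hat w$ has compact support. Put
$$f_j(x,Z)=w(Z/r)\,\Theta_1(\zeta_jv_Z)(x).$$
For fixed $x$, the map $u\mapsto\Theta_1u(x)$ is a distribution in $\xi$, and
$$v_Z(\xi)=\frac1{2\pi}\int\hat v(p)\,e^{ip\xi}\,
e^{i\langle Z,\,p(1,\xi,\xi^2)\rangle}dp .$$
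So the Fourier transform of $f_j(x,\cdot)$ is supported within
$O(1/r)=O(Mh^2)$ of the $j$-th sector dilated by $M$. Apply (4.1) for each $x$, and
then Minkowski's inequality in $x$. With norms taken on $X\times\R^3$,
$$r^{1/2}\min_{|Z|\le r}\cN(\zeta v_Z)\ll\Bigl\|\sum f_j\Bigr\|_6
\ll M^\eps\Bigl(\sum\|f_j\|_6^2\Bigr)^{1/2}.\eqno(4.5)$$

Let $|Z|\le h$ and $u=\zeta_jv_Z$. Up to a unimodular constant, the function
$\tilde u(\xi)=h^{1/2}u(\xi_j+h\xi)$ is a $G$-translate of $u$, and it is supported
in $[-1,1]$. By (4.2),
$$\cN(u)=\cN(\tilde u)\ll(hM)^s\sum_{i\le k}(hM)^{-i}\|\tilde u^{(i)}\|_2
\ll(hM)^sY_j,$$
where
$$Y_j=\sum_{i\le k}M^{-i}\|v^{(i)}\|_{L^2(|\xi-\xi_j|\le Ch)},\qquad
\sum_jY_j^2\ll1 .$$
For $|Z|>h$ we have $|Z|/r>M^{1/2}$, while $\cN(u)$ is bounded by a fixed power of
$M(1+|Z|)$. This region is negligible by the decay of $w$. Hence the right-hand side
of (4.5) is $O(r^{1/2}M^\eps(hM)^s)$. Together with (4.4), this gives
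(4.3).\hfill$\square$

\sect{\S5. Proof of Theorem 1.1}

\punkt{5.1. The two varying forms.}
For $j=2,3$ put
$$F_j(x)=\sum_{n\in\Z}w_n|\Theta_je_n(x)|^2,\qquad w_n=(1+n^2/T^2)^{-10}.$$
By the local Sobolev inequality, the series converges in $C^1$ on compact sets. Its
sum is invariant under rotations, so it is a function on $Y$.

\smallskip
{\sc Lemma 5.1.} {\it We have $|\nabla F_j|\le CF_j$ with an absolute constant
$C$.}

{\sc Proof.} Write $b_n=\Theta_je_n$ and $s=\frac12+it_j$. Using (2.1),
$\overline{E_+}=-E_-$ and $1-\bar s=s$, we find
$$E_+F_j=\sum w_n\bigl[(n+s)b_{n+1}\bar b_n-(n-\bar s)b_n\bar b_{n-1}\bigr]
=\sum(w_n-w_{n+1})(n+s)\,b_{n+1}\bar b_n .$$
Here $|w_n-w_{n+1}|\ll w_n/(T+|n|)$ and $|n+s|\ll T+|n|$. So $|E_+F_j|\ll F_j$, and
$F_j$ is real.\hfill$\square$

\smallskip
If $Y$ is compact, it follows that
$$\sup F_j\ll\int_XF_j=\sum w_n\ll T.\eqno(5.1)$$

\punkt{5.2. The main inequality.}
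We state it in a form that also serves the Addendum.

\smallskip
{\sc Proposition 5.2.} {\it Let $\Gamma$ be any lattice, and let $\Theta_1$ satisfy
{\rm(2.2)}. Let $\Theta_2$, $\Theta_3$ be continuous intertwining maps into
$C^\infty(X)$, not necessarily isometric, such that
$\cF=\|(F_2F_3)^{1/2}\|_{L^{6/5}(X)}$ is finite. Then}
$$|a_\pm|\ll T^{-1/2+\eps}\min(T,R^2)^{1/6}\,\cF .$$

{\sc Proof.} Put $u_\ell=\Theta_1e_{-\ell}$, $b_n=\Theta_2e_n$,
$c_m=\Theta_3e_{-m}$. By (2.2) and the definition of $F_j$,
$$\int_X|u_\ell b_nc_m|\ll(1+|\ell|)^k(1+|n|)^{10}(1+|m|)^{10}\cF .\eqno(5.2)$$
So $\Lambda$ is well defined and continuous, and Lemma 2.1 applies. By (2.6),
$$a_+\Lambda_+(\cT)=\int_X\sum_{n,m}\tau(n,n-m)\,u_{n-m}\,b_nc_m .\eqno(5.3)$$
Replacing $\cT(\theta)$ by $\cT(-\theta)$ gives the same formula for $a_-$, with the
signs of all weights reversed. It therefore suffices to treat $a_+$. For bounded
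$\gamma$ the claim follows from (5.2) and (5.3), so let $\gamma$ be large.

Suppose first that $\beta\ge\gamma^\delta$. By (5.2), the error term of (2.8)
contributes $O(T^{-1}\cF)$ to (5.3). The main term is
$$(\gamma\beta)^{-1/2}\int_X\sum_{n,m}A(n,m)\,b_nc_m ,$$
with $A$ as in Proposition 3.2. Only indices $|n|,|m|\ll T$ occur. So the inner sum is
$O(\|A(x)\|_{\rm op}(F_2F_3)^{1/2})$. By Proposition 4.1, the functions
$u_\ell/(C\gamma^\eps)$ satisfy (3.6). H\"older's inequality and Proposition 3.2 give
$$|a_+|\ll(\gamma\beta)^{-1/2}\,\gamma^\eps\beta^{1/2}
\min(\gamma,\beta^2)^{1/6}\,\cF ,$$
as required.

Now let $\beta<\gamma^\delta$. In (2.6), regard the factor containing $\beta$ as part
of the amplitude. Integrate by parts $k+12$ times in $\psi$, and use the second
derivative test in $\rho$. This gives
$$\tau(n,\ell)\ll\gamma^{-1/2}R^{k+13}(1+|\ell|)^{-k-12}.$$
Further integration by parts in $\rho$ shows that the terms with $|n|>C\gamma$ are
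negligible. For the others,
$$\sum_{|n|\le C\gamma}|b_nc_{n-\ell}|\ll(1+|\ell|)^{10}(F_2F_3)^{1/2}.$$
Hence $|a_+|\ll\gamma^{-1/2}R^{k+13}\cF$. It remains to take
$\delta=\eps/(k+13)$.\hfill$\square$

\punkt{5.3. End of the proof.}
For compact $Y$, (5.1) gives $\cF\ll T$. So
$$|a_\pm|^2\ll T^{1+\eps}\min(T,R^2)^{1/3}.$$
Theorem 1.1 now follows from (2.5).\hfill$\square$

\bigskip
\begin{center}\Large\bf Addendum.\\ The modular group\end{center}

Let $\Gamma=\PSL_2(\Z)$, and let $\phi_1$ be a cusp form. We allow one of $\phi_2$,
$\phi_3$ to be an Eisenstein series $E(z,\frac12+it)$ with $t\ge1$. All that is needed
is a substitute for (5.1).

\punkt{A.1. Behaviour in the cusp.}
Let $\phi$ be an $L^2$-normalized Hecke--Maass cusp form, or such an Eisenstein series,
with parameter at most $T$. Let $\Theta$ be the intertwining map with
$\Theta e_0=\phi$, and define $F$ as in 5.1. At the point $z=\xi+iy$ we have the
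Fourier expansion (see \cite{BH})
$$\Theta e_n=\kappa_n(y)+\varrho\sum_{j\ne0}\pm\frac{\lambda(|j|)}{\sqrt{|j|}}\,
W_n(jy)\,e^{2\pi ij\xi},\qquad\int_\R|W_n(p)|^2\frac{dp}{|p|}=1 .$$
For a cusp form, $\kappa_n=0$ and $|\varrho|^2\asymp1/L(1,{\rm Ad}\,\phi)$. For an
Eisenstein series, $|\kappa_n(y)|\le2y^{1/2}$ and
$|\varrho|^2\asymp|\zeta(1+2it)|^{-2}$. We use the bounds
$$\sum_{j\le J}|\lambda(j)|^2\ll T^\eps J^{1+\eps},\qquad
T^{-\eps}\ll L(1,{\rm Ad}\,\phi),\ |\zeta(1+2it)|\ll T^\eps .\eqno({\rm A}.1)$$
For cusp forms they are due to Iwaniec \cite{Iw} and Hoffstein--Lockhart \cite{HL}.
For Eisenstein series they are classical.

\smallskip
{\sc Lemma A.1.} {\it Let $y\ge\sqrt3/2$. Then $F(z)\ll T^{1+\eps}$ for a cusp form,
and $F(z)\ll T^{1+\eps}y$ for an Eisenstein series.}

{\sc Proof.} Multiplication of $W_n(p)$ by $2\pi ip$ is the action of a fixed element
of the Lie algebra. By (2.1) and H\"older's inequality,
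$\int|W_n|^2|p|^{\eps-1}dp\ll(T+|n|)^\eps$. For $y_0\ge1/4$, Parseval's formula and
(A.1) give
$$\int_{y_0}^\infty\!\!\int_0^1|\Theta e_n-\kappa_n|^2\frac{d\xi\,dy}{y^2}
=|\varrho|^2\int_\R|W_n(p)|^2\sum_{1\le j\le|p|/y_0}|\lambda(j)|^2\,\frac{dp}{p^2}
\ll\frac{(T+|n|)^\eps}{y_0}.$$
By Lemma 5.1, $F(z)$ is bounded by a constant times the integral of $F$ over a small
fixed hyperbolic disc centred at $z$. By periodicity,
$$F(z)\ll y\int_{y/2}^{2y}\!\int_0^1F(\xi+iy')\,\frac{d\xi\,dy'}{y'^2}.$$
The nonconstant terms contribute $O(T^{1+\eps})$. The terms $\kappa_n$ contribute
$O(Ty)$.\hfill$\square$

\punkt{A.2. Proof of Theorem 1.2.}
The function $y^{3/5}$ is integrable over the fundamental domain. So Lemma A.1 gives
$\cF\ll T^{1+\eps}$, both for two cusp forms and for a cusp form together with an
Eisenstein series. By Proposition 5.2,
$$|a_++a_-|^2\ll T^{1+\eps}\min(T,R^2)^{1/3}.\eqno({\rm A}.2)$$

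In case a), Watson's formula \cite{Wat} states that
$|\int\phi_1\phi_2\phi_3|^2$ is a constant multiple of
$$|\Lambda_+(e_0,e_0,e_0)|^2\,
\frac{L(\frac12,\phi_1\times\phi_2\times\phi_3)}{\prod_jL(1,{\rm Ad}\,\phi_j)} .$$
Here we have written the archimedean factors by means of (2.4). In case b), take $f$ and
$E(z,\frac12+it)$ for $\phi_2,\phi_3$, in the order of their parameters. The
Rankin--Selberg unfolding gives the same expression, with the fraction replaced by
$$\frac{|L(\frac12+it,\phi_1\times f)|^2}
{|\zeta(1+2it)|^2\,L(1,{\rm Ad}\,\phi_1)\,L(1,{\rm Ad}\,f)} .$$
In both cases the fraction is thus a constant multiple of $|a_++a_-|^2$. The theorem
follows from (A.1) and (A.2).\hfill$\square$

\smallskip
{\sc Remark.} The fixed form must satisfy (2.2), so it cannot be an Eisenstein series.
For this reason we obtain no bound for $L(\frac12,\phi_2\times\phi_3)$ with both forms
varying.

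\begin{thebibliography}{99}\small

\bibitem{A+} A. Adve, J. Bonifacio, P. Kravchuk, D. Maz\'a\v c, S. Pal, A. Radcliffe,
G. Rogelberg, {\it Weyl bound for trilinear periods via conformal bootstrap},
arXiv:2508.20576.

\bibitem{Ara} H. Araki, {\it On an inequality of Lieb and Thirring}, Lett. Math. Phys.
19 (1990).

\bibitem{BR1} J. Bernstein, A. Reznikov, {\it Analytic continuation of representations
and estimates of automorphic forms}, Ann. of Math. 150 (1999).

\bibitem{BR2} J. Bernstein, A. Reznikov, {\it Estimates of automorphic functions},
Mosc. Math. J. 4 (2004).

\bibitem{BR3} J. Bernstein, A. Reznikov, {\it Subconvexity bounds for triple
$L$-functions and representation theory}, Ann. of Math. 172 (2010).

\bibitem{BH} V. Blomer, G. Harcos, {\it The spectral decomposition of shifted
convolution sums}, Duke Math. J. 144 (2008).

\bibitem{BJN} V. Blomer, S. Jana, P. D. Nelson, {\it The Weyl bound for triple product
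$L$-functions}, Duke Math. J. 172 (2023).

\bibitem{BD} J. Bourgain, C. Demeter, {\it The proof of the $l^2$ decoupling
conjecture}, Ann. of Math. 182 (2015).

\bibitem{CLTT} M. Christ, X. Li, T. Tao, C. Thiele, {\it On multilinear oscillatory
integrals, nonsingular and singular}, Duke Math. J. 130 (2005).

\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung, P. Zorin-Kranich, {\it A short proof of
$\ell^2$ decoupling for the moment curve}, Amer. J. Math. 143 (2021).

\bibitem{HL} J. Hoffstein, P. Lockhart, {\it Coefficients of Maass forms and the Siegel
zero}, Ann. of Math. 140 (1994).

\bibitem{Hor} L. H\"ormander, {\it The analysis of linear partial differential
operators I}, Springer, 1983.

\bibitem{HMN} Y. Hu, Ph. Michel, P. D. Nelson, {\it The subconvexity problem for
Rankin--Selberg and triple product $L$-functions}, preprint, 2022.

\bibitem{HY} P. Humphries, L. Yang, {\it Rankin--Selberg subconvexity via spectral
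reciprocity}, arXiv:2606.11451.

\bibitem{Iw} H. Iwaniec, {\it Small eigenvalues of Laplacian for $\Gamma_0(N)$}, Acta
Arith. 56 (1990).

\bibitem{JM} M. Jutila, Y. Motohashi, {\it Uniform bounds for Rankin--Selberg
$L$-functions}, Proc. Sympos. Pure Math. 75 (2006).

\bibitem{Li} Z. K. Li, {\it An $l^2$ decoupling interpretation of efficient
congruencing: the parabola}, Rev. Mat. Iberoam. 37 (2021).

\bibitem{MV} Ph. Michel, A. Venkatesh, {\it The subconvexity problem for ${\rm GL}_2$},
Publ. Math. IH\'ES 111 (2010).

\bibitem{Ner} Yu. A. Neretin, {\it Some continuous analogs of expansion in Jacobi
polynomials and vector valued hypergeometric orthogonal bases}, arXiv preprint,
September 2003.

\bibitem{Sam} H. J. Samuelsen, {\it Decoupling for Schatten class operators in the
setting of quantum harmonic analysis}, preprint, 2024.

\bibitem{Sar} P. Sarnak, {\it Integrals of products of eigenfunctions}, Int. Math. Res.
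Not. (1994).

\bibitem{Wan} Z. Wang, {\it Weyl bounds for ${\rm GL}_2\times{\rm GL}_2$
Rankin--Selberg $L$-functions via short spectral moments}, arXiv:2610.27804.

\bibitem{Wat} T. C. Watson, {\it Rankin triple products and quantum chaos}, thesis,
Princeton, 2002; arXiv:0810.0425.

\end{thebibliography}
\end{document}
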